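\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Harmonic mappings of the ball onto space]
{Invertible harmonic mappings of the ball\\ onto the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 3$ we construct harmonic diffeomorphisms of the
unit ball onto $\R^n$. Thus the classical nonexistence theorem of T.~Rad\'o
holds in the plane only. We also show that the inequality of E.~Heinz fails
in dimension three.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
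Let $B$ be the open unit ball of $\R^n$, $n\geq2$. We consider the
solutions $U\in C^2(B;\R^n)$ to
\begin{equation}\label{laplace}
\Delta U=0\quad\hbox{in}\quad B,
\end{equation}
and we ask whether one of them can be a homeomorphism of $B$ onto the whole
of $\R^n$.

In the plane, the answer goes back to 1927 \cite{rado}.

\begin{theorem}[T. Rad\'o]\label{rado.th}
If $n=2$, no solution to \eqref{laplace} is a homeomorphism of $B$ onto
$\R^2$.
\end{theorem}

A quantitative form of this fact was found by Heinz \cite{heinz}.

\begin{theorem}[E. Heinz]\label{heinz.th}
Let $n=2$. There is an absolute constant $c>0$ such that $|DU(0)|\geq c$
for every harmonic homeomorphism $U$ of $B$ onto itself with $U(0)=0$.
\end{theorem}

Both Theorems come from the theory of minimal surfaces. The first shows that
entire minimal graphs are conformally planes, which leads to Bernstein's
Theorem. The second gives curvature estimates for minimal graphs, and its
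best constant was determined by Hall \cite{hall}. We refer to Duren's book
\cite{duren} for the planar theory, and to Zhong \cite{zhong} for its recent
sharp growth and covering estimates.

Whether Theorem \ref{rado.th} extends to space has been an open problem, see
the collection by Bshouty and Lyzzaik \cite{bl}. We know of no previous
answer in any dimension $n\geq3$. The usual planar tools are unavailable.
Wood \cite{wood} showed that the Jacobian of a harmonic homeomorphism may
vanish, and Laugesen \cite{laugesen} showed that the harmonic extension of a
homeomorphism of the sphere need not be injective. These examples do not
decide the question, since they say nothing about the size of the range of
an injective solution. For recent progress in higher dimensions on another
planar obstruction, the Nitsche bound for annuli, see \cite{dllm}.

Our main result settles the problem in all dimensions.

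\begin{theorem}\label{main.th}
Let $n\geq3$. There exists a harmonic diffeomorphism of $B$ \emph{onto}
$\R^n$. Moreover, there is a sequence of such diffeomorphisms which
converges to the identity, uniformly on compact subsets of $B$.
\end{theorem}

\begin{remark}\label{rem:an}
Our criterion resembles the approach of Alessandrini and Nesi \cite{an} to planar
invertibility. They obtain $\det DU\neq0$ by excluding critical points for
\emph{every linear combination} of the components of $U$. They also observe
that, where the image of the boundary touches a support line, what matters
is the sign of the normal derivative of a single combination. Their winding
number count is not available in space. Here we arrange that the
image of each level surface of the last component is swept out by
ellipsoids. Then \emph{every} point is a support point, and invertibility
reduces to the monotonicity of support functions, see Proposition
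\ref{crit}. As in the shear construction of Clunie and Sheil--Small
\cite{css}, revisited in \cite{an}, we keep the last component fixed and
deform the others.
\end{remark}

\begin{remark}\label{rem:proper}
The deformations are fast oscillations, nearly orthogonal to the position
vector, which increase its length at second order. This device is familiar
from the work of Nash \cite{nash} and Nadirashvili \cite{nad}. We also
recall that \emph{proper} harmonic mappings of the disk into the plane were
constructed by Bo\v{z}in \cite{bozin} and by Forstneri\v{c} and Globevnik
\cite{fg}. By Theorem \ref{rado.th} they cannot be injective. The new point
here is Theorem \ref{shear.th}: in space, there are oscillations which
preserve injectivity and whose amplitude does \emph{not} depend on the
mapping being deformed.
\end{remark}

The construction can also be stopped at a prescribed boundary. In this way
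we find that Theorem \ref{heinz.th} fails already in $\R^3$.

\begin{theorem}\label{noheinz.th}
Let $n\geq3$ be odd and let $1<L<\infty$. There is a sequence of harmonic
diffeomorphisms of $B$ onto $LB$, fixing the origin, which converges to the
identity uniformly on compact subsets of $B$. Consequently, for every
$\eps>0$ there is a harmonic diffeomorphism $U$ of $B$ onto itself such that
$U(0)=0$ and $|DU(0)|<\eps$.
\end{theorem}

Here is the plan of the paper.

Section \ref{sec:classical} lists the three standard facts on which we rely.

In Section \ref{sec:prelim} we fix the last component $w$ of our mappings
and describe the remaining ones by a matrix valued harmonic function $A$.
Proposition \ref{crit} gives a differential inequality for $A$ which implies
invertibility, and it identifies the range.

Section \ref{sec:shear} contains the main step, Theorem \ref{shear.th}. It
enlarges the range by a definite factor, while it preserves the inequality
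and changes $A$ as little as we wish on a compact set.

In Section \ref{sec:main} we iterate this step and prove Theorems
\ref{main.th} and \ref{noheinz.th}.

\section{Classical tools}\label{sec:classical}
From now on $n\geq3$ and $m=n-1$. We write $x=(y,t)\in\R^m\times\R$ and
$r=|y|$, and we set
\begin{equation*}
H=\{(r,t): r\geq0,\ r^2+t^2<1\},\qquad
\gamma=\{(r,t): r>0,\ r^2+t^2=1\}.
\end{equation*}
Let $B^*$ be the unit ball of $\R^{m+2}\times\R=\R^{n+2}$. A function on
$B^*$, or on $\overline{B^*}$, is called \emph{invariant} if it has the form
$F(|y^*|,t)$, with $y^*\in\R^{m+2}$. We identify it with the function
$F(r,t)$. Matrices carry the operator norm, and inequalities between
symmetric matrices are meant in the sense of quadratic forms.

\begin{theorem}[Dirichlet problem]\label{cz.th}
The harmonic extension of a function in $C^\infty(\partial B^*)$ belongs to
$C^\infty(\overline{B^*})$. If $n+2<q<\infty$ and
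$F\in C^\infty(\overline{B^*})$ vanishes on $\partial B^*$, then
\begin{equation*}
\|F\|_{C^1(\overline{B^*})}\leq C(n,q)\,\|\Delta F\|_{L^q(B^*)}.
\end{equation*}
\end{theorem}
\begin{proof}
See \cite[Theorem 6.19]{gt} for the first statement. The second follows from
the $W^{2,q}$ estimate \cite[Lemma 9.17]{gt} and the Sobolev embedding.
\end{proof}

By uniqueness, invariant boundary data have an invariant harmonic extension.

\begin{lemma}[G. Glaeser]\label{glaeser}
If $a\in C^\infty_c(\R^2)$ and $a\geq0$, then $|\nabla a|\leq C\sqrt a$ for
some constant $C$ depending on $a$.
\end{lemma}
\begin{proof}
Let $M>0$ bound the Hessian of $a$. By Taylor's formula,
$a+\nabla a\cdot h+\frac M2|h|^2\geq0$ for all $h\in\R^2$. Choose
$h=-\nabla a/M$.
\end{proof}

The last fact explains the role of $B^*$.

\begin{lemma}\label{lift}
If $F$ is invariant and harmonic in $B^*$, then $F(|y|,t)\,y_i$ is harmonic
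in $B$, for $i=1,\dots,m$.
\end{lemma}
\begin{proof}
The function $F(|y|,t)$ is smooth in $B$, being a restriction of $F$ to a
subspace. For $r>0$ the Laplacian of $Fy_i$ is
$(F_{rr}+\frac{m+1}{r}F_r+F_{tt})\,y_i$, and the expression in brackets is
the Laplacian of $F$ in $B^*$.
\end{proof}

\section{Preliminary results}\label{sec:prelim}

\begin{definition}\label{w.def}
Given $\delta>0$ and $p\geq1$, we set
\begin{equation*}
w=t+\delta\big(R_+^{2-n}-R_-^{2-n}\big),\qquad
R_\pm=\sqrt{r^2+(t\mp p)^2}.
\end{equation*}
This function is harmonic in $B$. We denote by $L$ its limit at the point
$(0,1)$. Thus
\begin{equation}\label{L}
L=1+\delta\big((p-1)^{2-n}-(p+1)^{2-n}\big)\ \hbox{ if } p>1,
\qquad L=+\infty\ \hbox{ if } p=1 .
\end{equation}
\end{definition}

The numbers $\delta,p$ remain fixed until Section \ref{sec:main}.

\begin{lemma}\label{w.lemma}
On $H\cup\gamma$ we have
\begin{equation}\label{w.ineq}
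w_t\geq1,\qquad r|w_r|\leq 2w_t,\qquad rw_t-tw_r\geq r .
\end{equation}
The range of $w$ is $(-L,L)$. For $|s|<L$, the set $\{w=s\}$ in
$H\cup\gamma$ is a graph
\begin{equation*}
t=\tau_s(r),\qquad 0\leq r\leq r_s,
\end{equation*}
which meets $\gamma$ exactly for $r=r_s>0$. The number $r_s$ depends
continuously on $s$, and $\tau_s(r)$ is smooth in $(s,r)$.
\end{lemma}
\begin{proof}
With $\delta'=(n-2)\delta$, we have, throughout the strip $|t|<1$,
\begin{equation*}
w_t=1+\delta'\big((p-t)R_+^{-n}+(p+t)R_-^{-n}\big)\geq 1,\qquad
w_r=-\delta' r\big(R_+^{-n}-R_-^{-n}\big).
\end{equation*}
On $H\cup\gamma$ one has $r^2\leq1-t^2\leq2(p\mp t)$, which gives the second
inequality in \eqref{w.ineq}. The third follows from
$rw_t-tw_r=r+\delta'pr(R_+^{-n}+R_-^{-n})$.

On $\gamma$ we have $w=f(t)$, where
\begin{equation}\label{f}
f(t)=t+\delta\big((1+p^2-2pt)^{1-n/2}-(1+p^2+2pt)^{1-n/2}\big)
\end{equation}
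is odd and increases strictly from $-L$ to $L$ on $(-1,1)$. Let $r_s$ be the
first coordinate of the only point of $\gamma$ where $w=s$. For fixed $r$,
the function $w(r,\cdot)$ increases from $-f(\sqrt{1-r^2})$ to
$f(\sqrt{1-r^2})$ along the corresponding chord. Hence it takes the value
$s$ if and only if $r\leq r_s$, and then it does so once. Since $w_t\geq1$
in the whole strip, the Implicit Function Theorem gives the smoothness of
$\tau_s(r)$.
\end{proof}

We shall differentiate along the level curves by means of the vector field
\begin{equation*}
Y=r\,\frac{\partial}{\partial r}-\frac{rw_r}{w_t}\,\frac{\partial}{\partial t}
\qquad\hbox{on }H\cup\gamma .
\end{equation*}
It vanishes for $r=0$. By \eqref{w.ineq} it is bounded, also near the poles:
\begin{equation}\label{Ybound}
|YF|\leq3|\nabla F| .
\end{equation}

\begin{definition}\label{UA.def}
Let $A$ be an invariant $C^1$ function, whose values are real $m\times m$
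matrices. We set
\begin{equation*}
U_A(y,t)=\big(A(|y|,t)\,y,\ w(|y|,t)\big),\qquad
P[A]=2AA^T+Y(AA^T).
\end{equation*}
We denote by $G_s(r)$ the value of $r^2AA^T$ at the point $(r,\tau_s(r))$,
and by $\ell_A$ the least singular value of $rA$.
\end{definition}

Since $Y(r^2AA^T)=r^2P[A]$, we have
\begin{equation}\label{G}
G_s(0)=0,\qquad G_s'(r)=r\,P[A](r,\tau_s(r)).
\end{equation}
Integrating, we see that for every $c>0$
\begin{equation}\label{lower}
P[A]\geq cI\ \hbox{ in }H\qquad\hbox{implies}\qquad
AA^T\geq\frac c2 I\ \hbox{ in }H .
\end{equation}

\begin{proposition}\label{crit}
Let $A$ be invariant and harmonic in $B^*$, and assume that $P[A]$ is
positive definite at every point of $H$. Then $U_A$ is a harmonic
diffeomorphism of $B$ onto
\begin{equation}\label{range}
\Big\{(\eta,s)\in\R^m\times(-L,L):\
\lim_{r\uparrow r_s}\ \eta\cdot G_s(r)^{-1}\eta<1\Big\}.
\end{equation}
Moreover, $\ell_A$ increases with $r$ along each level curve of $w$.
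\end{proposition}
\begin{proof}
By Lemma \ref{lift}, $U_A$ is harmonic. By \eqref{G}, both $G_s'(r)$ and
$G_s(r)$ are positive definite for $0<r<r_s$. This proves the last
statement, and it shows that $A$ is invertible for $r>0$. The same is true
for $r=0$, where $P[A]=2AA^T$.

Suppose that $\det DU_A$ vanishes at a point $x\in B$. Then a nontrivial
linear combination
\begin{equation*}
u_\xi+\beta w,\qquad u_\xi=\xi\cdot Ay,\quad (\xi,\beta)\in\R^m\times\R,
\end{equation*}
of the components of $U_A$ has a critical point at $x$. We have $\xi\neq0$,
because $w_t\geq1$. Hence $x$ is a critical point of the restriction of
$u_\xi$ to the level surface $\{w=s\}$ through $x$. This surface is a graph
over $\{|y|<r_s\}$, and on it
\begin{equation*}
u_\xi=b(r)\cdot y,\qquad b(r)=A(r,\tau_s(r))^T\xi\neq0 .
\end{equation*}
At $y=0$ the gradient is $b(0)\neq0$. If $y\neq0$, the derivatives tangent
to the sphere $|y|=r$ vanish only for $y=\pm rb/|b|$. At these points the
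radial derivative is
\begin{equation*}
\pm\frac{b}{|b|}\cdot(rb)'=\pm|rb|'
=\pm\frac{d}{dr}\sqrt{\xi\cdot G_s(r)\xi}\neq0 .
\end{equation*}
This contradiction shows that $\det DU_A\neq0$ everywhere in $B$.

Next, $U_A$ maps the surface $\{w=s\}$ into $\R^m\times\{s\}$. The point
$y=0$ goes to $\eta=0$, and the sphere $|y|=r>0$ is mapped bijectively onto
the ellipsoid $\eta\cdot G_s(r)^{-1}\eta=1$. For fixed $\eta\neq0$, the
function $r\mapsto\eta\cdot G_s(r)^{-1}\eta$ tends to $+\infty$ as $r\to0$.
It is strictly decreasing, since $(G_s^{-1})'=-G_s^{-1}G_s'G_s^{-1}$. So it
takes the value $1$ at most once in $(0,r_s)$, and it does take it precisely
when its limit at $r_s$ is less than $1$. Thus $U_A$ is injective, with
range \eqref{range}.
\end{proof}

\section{A shear construction in space}\label{sec:shear}

\begin{definition}
We denote by $\mathcal A$ the class of invariant functions
$A\in C^\infty(\overline{B^*};\R^{m\times m})$ which are harmonic in $B^*$.
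\end{definition}

We fix two skew--symmetric $m\times m$ matrices $J_1,J_2$. If $m$ is even,
$J_1$ is the standard complex structure of $\R^m$, and $J_2=0$. If $m$ is
odd, so that $m\geq3$, $J_1$ is the standard complex structure in the first
$m-1$ coordinates and $J_2$ is that in the last $m-1$ coordinates, both
extended by zero. In either case
\begin{equation}\label{S}
S=-\tfrac12\big(J_1^2+J_2^2\big)\qquad\hbox{satisfies}\qquad
\tfrac12I\leq S\leq I .
\end{equation}

The following Theorem is the inductive step of our construction. Note that
the number $a_0$ is chosen \emph{before} $A$.

\begin{theorem}\label{shear.th}
For every compact arc $\gamma'\subset\gamma$ there exists
$a_0\in(0,\frac12]$ with the following property. Let $A\in\mathcal A$
satisfy $P[A]\geq cI$ in $H$, with $c>0$. Let $\alpha\in C^\infty(\gamma)$
be supported in $\gamma'$, with $0\leq\alpha\leq a_0$. Then, for every
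compact set $T\subset B^*$ and every $\eps>0$, there exists
$\widetilde A\in\mathcal A$ such that
\begin{gather}
P[\widetilde A]\geq(c-\eps)I\ \hbox{ in }H,\qquad
|\widetilde A-A|\leq\eps\ \hbox{ on }T,\label{keep}\\
\big(1+\tfrac14\alpha^2\big)AA^T\leq\widetilde A\widetilde A^T
\leq\big(1+2\alpha^2\big)AA^T\quad\hbox{on }\gamma .\label{gain}
\end{gather}
If $m$ is even and $A$ takes values in $\R I+\R J_1$, the same holds for
$\widetilde A$.
\end{theorem}

For $r>0$ we use the coordinates $\sigma\geq0$, $0<\vartheta<\pi$, defined
by
\begin{equation*}
(r,t)=e^{-\sigma}(\sin\vartheta,\cos\vartheta),
\end{equation*}
so that $\gamma=\{\sigma=0\}$. We set
$e_\lambda=e^{\lambda(-\sigma+i\vartheta)}$ for $\lambda\geq1$. We need two
Lemmas. The first provides the profile of the oscillation, and the second
describes its harmonic extension.

\begin{lemma}\label{profile}
For $z=z_1+iz_2\in\mathbb C$, let
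\begin{equation*}
N=z_1J_1+z_2J_2,\qquad \Pi(z)=I+N+\tfrac12\big(N^2+|z|^2S\big).
\end{equation*}
Then $\Pi(z)=I+\re(C_1z+C_2z^2)$ for suitable complex matrices $C_1,C_2$.
Furthermore
\begin{equation}\label{Gamma}
\Gamma(z):=\Pi(z)\Pi(z)^T=I+|z|^2S+Z(z),
\end{equation}
where, for some $C_0=C_0(n)$ and all $|z|\leq1$, $v\in\mathbb C$,
\begin{equation}\label{Z}
|Z(z)|\leq C_0|z|^3,\qquad |DZ(z)[v]|\leq C_0|z|^2|v| .
\end{equation}
\end{lemma}

\begin{lemma}\label{layer}
Let $F\in C^\infty(\overline{B^*};\mathbb C)$ be invariant, with support in
$\{r>0\}$, and let
\begin{equation*}
\mathcal TF=-2F_\sigma+2iF_\vartheta+n(1+i\cot\vartheta)F .
\end{equation*}
Let $h_\lambda$ be the harmonic function in $B^*$ with the same boundary
values as $Fe_\lambda$. Then
\begin{equation*}
\big\|h_\lambda-\big(F+\tfrac12\sigma\,\mathcal TF\big)e_\lambda
\big\|_{C^1(\overline{B^*})}\to0\qquad\hbox{as }\lambda\to\infty .
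\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{profile}]
Let $Q=\frac12(N^2+|z|^2S)$. The Laplacian of $N^2$ with respect to $z$ is
$2(J_1^2+J_2^2)=-4S$. Hence the entries of $N$ and $Q$ are homogeneous
harmonic polynomials, of degrees one and two. This proves the first
statement. Since $N$ is skew--symmetric and $Q$ is symmetric,
\begin{equation*}
\Pi\Pi^T=(I+Q+N)(I+Q-N)=I+(2Q-N^2)+(NQ-QN+Q^2).
\end{equation*}
The first bracket on the right equals $|z|^2S$. The second is a polynomial
with terms of degrees three and four only.
\end{proof}

\begin{proof}[Proof of Lemma \ref{layer}]
On invariant functions the Laplacian of $\R^{n+2}$ equals
$e^{2\sigma}\mathcal M$, where
\begin{equation*}
\mathcal M=\partial_\sigma^2+\partial_\vartheta^2-n\,\partial_\sigma
+n\cot\vartheta\,\partial_\vartheta .
\end{equation*}
For any smooth $\Phi$, direct computation gives
\begin{equation*}
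\mathcal M(\Phi e_\lambda)=(\lambda\mathcal T\Phi+\mathcal M\Phi)e_\lambda,
\qquad \mathcal T(\sigma\Phi)=-2\Phi+\sigma\mathcal T\Phi .
\end{equation*}
Choosing $\Phi=F+\frac12\sigma\mathcal TF$, we get
$\mathcal T\Phi=\frac12\sigma\mathcal T^2F$, and therefore
\begin{equation*}
|\Delta(\Phi e_\lambda)|\leq C(1+\lambda\sigma)e^{-\lambda\sigma},
\end{equation*}
with $C$ independent of $\lambda$. By dominated convergence,
$\Delta(\Phi e_\lambda)\to0$ in $L^q(B^*)$ for every $q<\infty$. Since
$h_\lambda-\Phi e_\lambda$ vanishes on $\partial B^*$, we conclude by
Theorem \ref{cz.th}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shear.th}]
\emph{Choice of $a_0$.} We identify $\gamma'$ with an interval of values of
$\vartheta$, and set $K=\{0\leq\sigma\leq1,\ \vartheta\in\gamma'\}$. Let
$\kappa=-Y\sigma+iY\vartheta$, so that
$Ye_\lambda=\lambda\kappa e_\lambda$. By \eqref{w.ineq},
\begin{equation*}
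\re\kappa=\frac{r\,(rw_t-tw_r)}{(r^2+t^2)\,w_t}>0\quad\hbox{on }K .
\end{equation*}
As $K$ is compact, we can fix $\mu>0$ and $a_0\in(0,\frac12]$ such that
\begin{equation}\label{a0}
C_0a_0\leq\tfrac14,\qquad \re\kappa-C_0a_0|\kappa|\geq\mu\quad\hbox{on }K .
\end{equation}
These numbers depend on $n$, $w$ and $\gamma'$ only.

\emph{Definition of $\widetilde A$.} Take $\chi\in C_c^\infty(-1,1)$, with
$0\leq\chi\leq1$ and $\chi(0)=1$. We set
\begin{equation*}
a=\chi(\sigma)\alpha(\vartheta),\qquad z=a\,e_\lambda,\qquad M=A\,\Pi(z),
\end{equation*}
where $a=z=0$ outside $K$. Let $A_\lambda\in\mathcal A$ be the harmonic
function with the same boundary values as $M$. We shall show that
$\widetilde A=A_\lambda$ has the required properties when $\lambda$ is
large.

On $\gamma$ we have $|z|=\alpha$ and
$A_\lambda A_\lambda^T=A\Gamma(z)A^T$. Hence \eqref{gain} follows from
\eqref{S}, \eqref{Gamma}, \eqref{Z} and \eqref{a0}, for every $\lambda$. If
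$m$ is even, $\Pi$ takes values in the algebra $\R I+\R J_1$, and this
proves the last statement of the Theorem. It remains to prove \eqref{keep}.

\emph{The error term.} In what follows, $C$ denotes constants independent of
$\lambda$ and of the point, and $\eps_\lambda$ denotes numbers, independent
of the point, which tend to $0$ as $\lambda\to\infty$. Both may depend on
$A$ and $\alpha$. Since $|z|=ae^{-\lambda\sigma}$ and $a\leq1$, Lemma
\ref{glaeser} gives
\begin{equation}\label{root}
(a+|\nabla a|)(1+\lambda\sigma)e^{-\lambda\sigma}
\leq C\sqrt a\,e^{-\lambda\sigma/2}=C|z|^{1/2}.
\end{equation}
By Lemma \ref{profile}, $M=A+\re(F_1e_\lambda+F_2e_{2\lambda})$, where
$F_k=a^kAC_k$. We apply Lemma \ref{layer} to the entries of $F_1$ and $F_2$.
Recalling that $A$ is harmonic, we find that $E=A_\lambda-M$ satisfies
\begin{equation*}
\Big\|E-\tfrac12\sigma\re\big(e_\lambda\mathcal TF_1
+e_{2\lambda}\mathcal TF_2\big)\Big\|_{C^1(\overline{B^*})}\leq\eps_\lambda .
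\end{equation*}
Now $|\mathcal TF_k|\leq C(a+|\nabla a|)$, $|\nabla\mathcal TF_k|\leq C$ and
$\sigma e^{-\lambda\sigma}\leq1/\lambda$. Thus, by \eqref{root},
\begin{equation}\label{E}
|E|\leq\eps_\lambda,\qquad |\nabla E|\leq C|z|^{1/2}+\eps_\lambda .
\end{equation}
Since $z\to0$ uniformly on $T$, we obtain $A_\lambda\to A$ uniformly on $T$.
This is the second half of \eqref{keep}.

The function $E$ vanishes on $\partial B^*$ and its gradient is bounded
uniformly in $\lambda$, so we also have $|E|\leq C\sigma$. On the other
hand, $|\nabla M|\leq C(1+\lambda|z|)$. Using \eqref{root} once more,
\begin{equation*}
|E|\,|\nabla M|\leq\eps_\lambda+C\lambda\sigma|z|
\leq\eps_\lambda+C|z|^{1/2}.
\end{equation*}
We combine this with \eqref{Ybound}, \eqref{E} and the identity
$A_\lambda A_\lambda^T-MM^T=ME^T+EM^T+EE^T$. The result is
\begin{equation}\label{step1}
\big|P[A_\lambda]-P[M]\big|\leq C|z|^{1/2}+\eps_\lambda\quad\hbox{in }H .
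\end{equation}

\emph{The main term.} We have $MM^T=A\Gamma(z)A^T$ and
$|\Gamma(z)-I|\leq C|z|^2$, while $A$ and $YA$ are bounded. Hence
\begin{equation}\label{step2}
\big|P[M]-P[A]-A\,Y\big(\Gamma(z)\big)A^T\big|\leq C|z|^2 .
\end{equation}
On $K$ we have $Yz=\lambda\kappa z+(Ya)e_\lambda$. By \eqref{root}, the
second summand contributes at most $C|z|^{1/2}$ to the norm of
$Y(\Gamma(z))$. By \eqref{S}, \eqref{Gamma}, \eqref{Z} and \eqref{a0}, the
contribution of the first is
\begin{equation*}
2\lambda|z|^2(\re\kappa)\,S+DZ(z)[\lambda\kappa z]
\geq\lambda|z|^2\big(\re\kappa-C_0a_0|\kappa|\big)I\geq\mu\lambda|z|^2I .
\end{equation*}
Outside $K$, both $z$ and $Y(\Gamma(z))$ vanish. By \eqref{lower},
\eqref{step1} and \eqref{step2}, we arrive at
\begin{equation*}
P[A_\lambda]\geq
\Big(c+\frac{c\mu}2\,\lambda|z|^2-C|z|^{1/2}-\eps_\lambda\Big)I
\quad\hbox{in }H .
\end{equation*}
Finally, the substitution $\rho=\lambda^{-2/3}\rho'$ shows that
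\begin{equation*}
\inf_{\rho\geq0}\Big(\frac{c\mu}2\lambda\rho^2-C\rho^{1/2}\Big)
=\lambda^{-1/3}\inf_{\rho'\geq0}
\Big(\frac{c\mu}2\rho'^2-C\rho'^{1/2}\Big)\to0
\quad\hbox{as }\lambda\to\infty .
\end{equation*}
So the first half of \eqref{keep} also holds for large $\lambda$.
\end{proof}

\begin{remark}
Condition \eqref{S} is the point where the plane is excluded. For $m=1$
there are no nonzero skew--symmetric matrices. The spheres $|y|=r$ are then
pairs of points, and there is no direction along which they can slide.
\end{remark}

\section{Proofs of the main Theorems}\label{sec:main}
Both proofs use the same passage to the limit, which we isolate first. We
fix positive numbers $s_j<L$ with $s_j\uparrow L$, and denote by $\gamma_j$
the compact arc of $\gamma$ where $|w|\leq s_j$.

\begin{lemma}\label{limit}
Let $\mathcal F\subset\mathcal A$ contain the constant $I$, and let
$\varrho_j$, $j\geq1$, be continuous functions on $(-L,L)$. Assume the
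following.
\begin{itemize}
\item[$(*)$] For every $j$, every $A\in\mathcal F$ with $P[A]\geq cI$ in
$H$, $c>0$, every compact $T\subset B^*$ and every $\eps\in(0,c)$, there is
$\widetilde A\in\mathcal F$ which satisfies \eqref{keep} and
$\ell_{\widetilde A}>\varrho_j(w)$ on $\gamma_j$.
\end{itemize}
Then, given a compact set $T_0\subset B^*$ and $\eps\in(0,1)$, there are
$A_j\in\mathcal F$, with $P[A_j]\geq I$, which converge locally uniformly in
$B^*$ to an invariant harmonic function $A$ such that $P[A]\geq I$ in $H$,
$|A-I|\leq\eps$ on $T_0$, and
\begin{equation}\label{reach}
\lim_{r\uparrow r_s}\ell_A(r,\tau_s(r))\geq\limsup_{j\to\infty}\varrho_j(s)
\qquad\hbox{for every }|s|<L .
\end{equation}
\end{lemma}
\begin{proof}
We start with $A_0=I$, for which $P[A_0]=2I$. Suppose that
$A_{j-1}\in\mathcal F$ and $T_{j-1}$ are given, with
$P[A_{j-1}]\geq(1+2^{1-j})I$. By $(*)$ there is $A_j\in\mathcal F$ such that
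\begin{equation*}
P[A_j]\geq(1+2^{-j})I\ \hbox{ in }H,\qquad
|A_j-A_{j-1}|\leq2^{-j}\eps\ \hbox{ on }T_{j-1},
\end{equation*}
and $\ell_{A_j}>\varrho_j(w)$ on $\gamma_j$. By continuity and Lemma
\ref{w.lemma}, there is $\theta_j\in(0,1)$ such that
$\ell_{A_j}>\varrho_j(s)$ at all the points
\begin{equation*}
x_{j,s}=\big(\theta_jr_s,\ \tau_s(\theta_jr_s)\big),\qquad |s|\leq s_j .
\end{equation*}
These form a compact subset of $H$. We choose a closed ball
$T_j\subset B^*$, centered at the origin and of radius at least $1-2^{-j}$,
which contains them and also contains $T_{j-1}$.

The sequence $A_j$ converges locally uniformly in $B^*$, and its limit $A$
satisfies $|A-A_j|\leq2^{-j}\eps$ on $T_j$ for all $j\geq0$. The functions
are harmonic, so their derivatives converge as well, and $P[A]\geq I$ in
$H$. For $|s|\leq s_j$ we have $\ell_A(x_{j,s})\geq\varrho_j(s)-2^{-j}$. By
Proposition \ref{crit}, $\ell_A$ increases along the level curves, and
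\eqref{reach} follows.
\end{proof}

Observe that $U_A(0)=0$ and that, whatever the value of $p\geq1$,
\begin{equation}\label{close}
|U_A(x)-x|\leq|A(|y|,t)-I|+\delta\,(1-|x|)^{2-n},\qquad x\in B .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main.th}]
We take $p=1$ and any $\delta>0$, so that $L=+\infty$. Let us verify $(*)$
for $\mathcal F=\mathcal A$ and $\varrho_j\equiv j$.

Choose a compact arc $\gamma'\subset\gamma$ which contains $\gamma_j$ in its
interior. Let $a_0$ be given by Theorem \ref{shear.th}, and let $\alpha$ be
as in that Theorem, with $\alpha=a_0$ on $\gamma_j$. Since $a_0$ does not
depend on $A$ or $c$, we may apply the Theorem $k$ times in succession,
always with this same $\alpha$ and with $\eps/k$ in place of $\eps$. The
resulting $\widetilde A$ satisfies \eqref{keep}. By \eqref{lower} and
\eqref{gain},
\begin{equation*}
\ell_{\widetilde A}^2\geq\frac c2\,r^2\Big(1+\frac{a_0^2}4\Big)^k
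\quad\hbox{on }\gamma_j .
\end{equation*}
As $r$ has a positive minimum on $\gamma_j$, the right hand side exceeds
$j^2$ if $k$ is large enough. This proves $(*)$.

Let $A$ be given by Lemma \ref{limit}. By \eqref{reach}, for every $s\in\R$
the least eigenvalue of $G_s(r)$ tends to $+\infty$ as $r\uparrow r_s$.
Hence the limit in \eqref{range} is $0$ for every $(\eta,s)$. By Proposition
\ref{crit}, $U_A$ is a harmonic diffeomorphism of $B$ onto $\R^n$. Letting
$\delta,\eps\to0$ and letting $T_0$ exhaust $B^*$, we obtain from
\eqref{close} a sequence of such mappings which converges to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noheinz.th}]
Now $m$ is even. By \eqref{L}, for every $\delta>0$ we can choose $p>1$ so
that $L$ has the prescribed value. Set
\begin{equation*}
\varrho(s)=\sqrt{L^2-s^2},\qquad \varrho_j=(1-2^{-j})\varrho .
\end{equation*}
Let $\mathcal F$ consist of those $A\in\mathcal A$ which take values in
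$\R I+\R J_1$ and satisfy $\ell_A<\varrho(w)$ on $\gamma$. For matrices in
$\R I+\R J_1$ we have $r^2AA^T=\ell_A^2I$.

The function $f$ in \eqref{f} is an odd power series with nonnegative
coefficients, and $f(1)=L$. Therefore $|f(t)|\leq L|t|$, and on $\gamma$
\begin{equation*}
r^2+w^2\leq1-t^2+L^2t^2<L^2 .
\end{equation*}
This means that $I\in\mathcal F$.

To verify $(*)$, choose $\gamma'$ and $a_0$ as in the previous proof. Let
$\psi\in C^\infty(\gamma)$ be supported in $\gamma'$, with $0\leq\psi\leq1$
and $\psi=1$ on $\gamma_j$. If $A\in\mathcal F$ and $P[A]\geq cI$, the
function $q=\ell_A^2/\varrho(w)^2$ is smooth on $\gamma$, and $0<q<1$. We
apply Theorem \ref{shear.th} with $\alpha=a_0\psi\sqrt{1-q}$. By
\eqref{gain}, and because $a_0\leq\frac12$, the new ratio $\widetilde q$
satisfies
\begin{equation*}
q+\tfrac14a_0^2\psi^2q(1-q)\leq\widetilde q\leq q+\tfrac12q(1-q)<1
\quad\hbox{on }\gamma .
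\end{equation*}
In particular $\widetilde A\in\mathcal F$ and $\widetilde q\geq q$. We
repeat this operation $k$ times, each time with the current ratio and with
$\eps/k$ in place of $\eps$. Then \eqref{keep} holds. If $q_0>0$ is the
minimum of the initial ratio on $\gamma_j$, the final ratio is at least
\begin{equation*}
1-\big(1-\tfrac14a_0^2q_0\big)^k\quad\hbox{on }\gamma_j .
\end{equation*}
Taking $k$ large, we obtain $(*)$.

Let $A_j$ and $A$ be given by Lemma \ref{limit}. Along the curve $\{w=s\}$,
each $\ell_{A_j}$ increases up to a value less than $\varrho(s)$. Hence
$\ell_A\leq\varrho(s)$ on this curve. Together with \eqref{reach}, this
gives
\begin{equation*}
G_s(r)\to\varrho(s)^2I\qquad\hbox{as }r\uparrow r_s .
\end{equation*}
By Proposition \ref{crit}, $U_A$ is a harmonic diffeomorphism of $B$ onto
\begin{equation*}
\{(\eta,s):|s|<L,\ |\eta|<\varrho(s)\}=LB .
\end{equation*}
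As before, \eqref{close} provides a sequence $U_k$ of such mappings which
converges to the identity.

By harmonicity, $DU_k(0)$ converges to the identity matrix. So, for large
$k$, $U=U_k/L$ is a harmonic diffeomorphism of $B$ onto itself with $U(0)=0$
and $|DU(0)|<2/L$. Since $L>1$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
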